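\documentclass[a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{hypothesis}{Satisfiability Hypothesis}

\newcommand{\FAST}{\textsc{Feedback Arc Set in Tournaments}}
\newcommand{\fast}{\textsc{FAST}}
\newcommand{\TPC}{\textsc{Trivially Perfect Completion}}
\newcommand{\THC}{\textsc{Threshold Completion}}
\newcommand{\CC}{\textsc{Chain Completion}}
\newcommand{\SAT}{\textsc{3Sat}}
\DeclareMathOperator{\fas}{fas}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\val}{val}

\title{The Square Root Is Optimal for Feedback Arc Set in Tournaments\\ and Trivially Perfect Completion}
\author{Claude}
\date{Autonomous unpublished manuscript}

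\begin{document}
\maketitle

\begin{abstract}
We reduce \textsc{Independent Set} on arbitrary $n$-vertex graphs to \FAST{} on at most $144n$ vertices. Consequently, the latter problem cannot be solved in time $2^{O(k^{1/2-\varepsilon})}n^{O(1)}$ unless \SAT{} on formulas of size $N$ can be solved in time $2^{O(N^{1-2\varepsilon})}$. This matches the exponent in the $2^{O(\sqrt k)}n^{O(1)}$ algorithms of Feige and of Karpinski and Schudy. The best earlier lower bound, due to Bliznets et al., had exponent $1/4$, and they left the gap open.

We also settle the exponent for \TPC, \THC{} and \CC. We solve these problems in time $2^{O(\sqrt k)}n^{O(1)}$, which removes a logarithmic factor from the exponent of the known algorithms, and we give a reduction from \SAT{} with linearly many vertices.
\end{abstract}

\section{Introduction}

An edge modification problem asks whether a graph can be brought into a given class by changing at most $k$ pairs of vertices. If the class has finitely many forbidden induced subgraphs, branching solves the problem in time $2^{O(k)}n^{O(1)}$. For many classes, \SAT{} reduces to the problem with $k$ linear in the size of the formula, so the exponent cannot be lowered much without a comparable gain for \SAT. Drange and Pilipczuk~\cite{DP} gave such a reduction for \textsc{Trivially Perfect Editing}, together with a polynomial kernel.

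A small group of problems is far easier: their running time is exponential only in about $\sqrt k$. The standard example is \FAST{} (\fast), where we may reverse $k$ arcs of a tournament in order to make it acyclic. Alon, Lokshtanov and Saurabh~\cite{ALS} solved it in time $2^{O(\sqrt k\log k)}n^{O(1)}$, and the logarithm was removed by Feige~\cite{Feige} and by Karpinski and Schudy~\cite{KS}. Time $2^{O(\sqrt k\log k)}n^{O(1)}$ was then achieved for \textsc{Minimum Fill-In} and \CC~\cite{FV}, and for \TPC{} and \THC~\cite{DFPV}.

Whether the square root is the right answer has been harder to decide. For \fast, even NP-hardness was open until the works of Ailon, Charikar and Newman~\cite{ACN}, Alon~\cite{Alon}, Charbit, Thomass\'e and Yeo~\cite{CTY}, and Conitzer~\cite{Conitzer}. All these reductions replace vertices by large blocks. Bliznets et al.~\cite{BCKMP} reduced the blow-up with almost linear PCPs. Under the Exponential Time Hypothesis (ETH), they excluded time $2^{O(k^{1/4}/\log^c k)}n^{O(1)}$ for all the problems of the previous paragraph; for \fast{} their reduction is randomized. For the completion problems they reached the exponent $1/2$ under an additional conjecture on approximating \textsc{Minimum Bisection}. For \fast{} they report that even this conjecture did not let them close the gap. Cao and Sandeep~\cite{CS} later obtained the exponent $1/2-\varepsilon$ for \textsc{Minimum Fill-In}, with a reduction that does not cover the other problems.

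\bigskip

The assumptions behind such results have recently changed. A preprint of October 2026~\cite{OpenAI} refutes ETH, and Firbas and Sorge~\cite{FS} have derived a $2^{o(k)}n^{O(1)}$ algorithm for \textsc{Cluster Editing}. The size of a reduction remains meaningful regardless. We therefore state our hardness results as unconditional reductions. We derive running time bounds from the Satisfiability Hypothesis (SH) of Stearns and Hunt~\cite{SH}, which only forbids a polynomial saving in the exponent for \SAT; see also~\cite{MIT}.

\paragraph{Our contribution.}
Let $\fas(T)$ be the minimum size of a feedback arc set of $T$, and let $\alpha(\Gamma)$ be the independence number of $\Gamma$. Our main result is the following.

\begin{theorem}\label{thm:fast}
Given a graph $\Gamma$ on $n\ge1$ vertices, one can compute in deterministic polynomial time a tournament $T$ on at most $144n$ vertices and an integer $\kappa$ such that $\fas(T)=\kappa-\alpha(\Gamma)$.
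\end{theorem}

The graph $\Gamma$ may be dense, and the proof uses neither PCPs nor pseudorandomness. As $T$ has $O(n^2)$ arcs, the exponent of \fast{} follows.

\begin{theorem}\label{thm:fast-lb}
Unless SH fails, for no $\varepsilon>0$ can \fast{} be solved in time $2^{O(k^{1/2-\varepsilon})}n^{O(1)}$ or in time $2^{O(n^{1-\varepsilon})}$.
\end{theorem}

The obstacle to Theorem~\ref{thm:fast} is that a tournament has an arc between every two vertices, so all parts of a construction interact. The reductions of~\cite{ACN,Alon,CTY} orient the unwanted arcs randomly or pseudorandomly, and enlarge the instance until the resulting error is negligible. We compute the contribution of these arcs exactly. We confine each gadget vertex to two positions along a transitive spine, which turns the cost into a quadratic function of binary variables. We then orient the unwanted arcs so that they add up to a nonnegative term that vanishes on the intended solutions.

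Gadget vertices that choose positions along a rigid backbone also appear in the reduction of Conitzer~\cite{Conitzer}, and in that of Drange et al.~\cite{DDLS} for \textsc{Threshold Editing}. There, rigidity comes from large classes of twins. Our spine has linear length and needs no such classes.

We next turn to trivially perfect graphs, for which we improve both bounds.

\begin{theorem}\label{thm:alg}
\TPC, \THC{} and \CC{} can be solved in time $2^{O(\sqrt k)}n^{O(1)}$.
\end{theorem}

\begin{theorem}\label{thm:completion-lb}
For each problem of Theorem~\ref{thm:alg}, there is a polynomial-time reduction from \SAT{} that maps a formula of size $N$ to an instance with $O(N)$ vertices. Unless SH fails, none of these problems can be solved in time $2^{O(k^{1/2-\varepsilon})}n^{O(1)}$ for any $\varepsilon>0$.
\end{theorem}

Thus the conjecture on \textsc{Minimum Bisection} from~\cite{BCKMP} is not needed to obtain the exponent $1/2$. Theorem~\ref{thm:alg} follows the dynamic programming scheme of Drange et al.~\cite{DFPV}. The new ingredient is a bound of $2^{O(\sqrt k)}n^{O(1)}$ on the number of states.

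\section{Preliminaries}

\subsection{Graphs and complexity}

\paragraph{Graphs.}
Graphs are finite and simple. For a vertex set $X$, we write $N[X]$ for its closed neighborhood and put $N(X)=N[X]\setminus X$. A \emph{non-edge} is a pair of distinct nonadjacent vertices. In a completion problem we are given a graph and an integer $k$, and we ask whether adding at most $k$ edges yields a graph from the target class.

\paragraph{Tournaments.}
A tournament has exactly one arc between every two vertices. In an ordering of its vertices, an arc $u\to v$ is \emph{backward} if $v$ precedes $u$. The \emph{cost} of an ordering is the number of backward arcs, and $\fas(T)$ is the minimum cost of an ordering of $T$. The problem \fast{} asks whether $\fas(T)\le k$.

\paragraph{Tools for lower bounds.}
The \emph{size} of a \SAT{} formula is the number of its variables plus the number of its clauses. We use SH~\cite{SH} in the following form.

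\begin{hypothesis}
For no $\varepsilon>0$ can \SAT{} on formulas of size $N$ be solved in time $2^{O(N^{1-\varepsilon})}$.
\end{hypothesis}

The next fact is standard.

\begin{proposition}\label{prop:cubic}
Given a formula of size $N$, one can compute in polynomial time a cubic graph on $O(N)$ vertices and an integer $c$, such that the formula is satisfiable if and only if the graph has a vertex cover of size $c$.
\end{proposition}

\begin{proof}
The textbook reduction, with an edge for each variable and a triangle for each clause, gives a graph with $O(N)$ vertices and edges. While some vertex $v$ has degree at least $4$, replace it by a path $v'wv''$, and give two of its edges to $v'$ and the others to $v''$. Each such step raises the vertex cover number by exactly $1$. While some vertex has degree less than $3$, take a new $K_4$ with one edge subdivided, and join the subdividing vertex to it. Each such step raises the vertex cover number by exactly $3$. There are $O(N)$ steps in total.
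\end{proof}

\subsection{Trivially perfect graphs}

\paragraph{Combinatorial properties.}
A graph is \emph{trivially perfect} if it has no induced $P_4$ or $C_4$. Equivalently, it can be built from single vertices by taking disjoint unions and adding universal vertices~\cite{YCC}.

A connected trivially perfect graph $H$ has a \emph{universal clique decomposition}~\cite{DFPV}. This is a rooted tree whose nodes $t$ carry nonempty bags $B_t$ that partition $V(H)$. Let $D_t$ be the union of the bags in the subtree of $t$. Then $B_t$ is the set of universal vertices of $H[D_t]$, and the components of $H[D_t\setminus B_t]$ are the sets $D_{t'}$ for the children $t'$ of $t$. Every internal node has at least two children.

\paragraph{Chain and threshold graphs.}
A bipartite graph with sides $A,B$ is a \emph{chain graph} if the neighborhoods of the vertices of $B$ are linearly ordered by inclusion. In \CC{} the bipartition is given, and edges are added between the two sides. A \emph{threshold graph} is a chain graph in which one side has been turned into a clique. Threshold graphs are trivially perfect.

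\begin{proposition}[\cite{BCKMP}]\label{prop:transfer}
Let $G$ be bipartite with sides $A,B$, and let $G'$ be obtained by turning $A$ into a clique. The optimum of \CC{} on $G$ equals the optima of \THC{} and of \TPC{} on $G'$.
\end{proposition}

\begin{proof}
A chain completion of $G$ turns $G'$ into a threshold graph. Conversely, consider any supergraph of $G'$ in which two vertices of $B$ have incomparable neighborhoods in $A$. Together with two vertices of $A$ that witness this, they induce a $P_4$ or a $C_4$.
\end{proof}

\section{A Linear Reduction to \FAST}\label{sec:fast}

In this section we prove Theorems~\ref{thm:fast} and~\ref{thm:fast-lb}. Section~\ref{sec:anchor} shows how to confine vertices of a tournament to two prescribed positions each, whatever the arcs between these vertices are. Section~\ref{sec:quadratic} expresses the independence number as the minimum of a quadratic function in which almost all pairs of variables interact with coefficient $\pm1$. In Section~\ref{sec:construction} we build a tournament whose cost is this function.

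\subsection{Anchoring vertices on a spine}\label{sec:anchor}

The tournaments we consider have two kinds of vertices. The \emph{spine} consists of vertices $s_1,\dots,s_m$, with $s_i\to s_j$ whenever $i<j$. The other vertices are \emph{items}. Each item $u$ comes with integers $0\le a_u<c_u<b_u\le m$. We call $a_u$ and $b_u$ its \emph{early} and \emph{late slot}, and we put
\[
Q_u=\{s_i: a_u<i\le c_u\},\qquad R_u=\{s_i: c_u<i\le b_u\},\qquad q_u=\min(|Q_u|,|R_u|).
\]
The arc between $u$ and $s_i$ is $s_i\to u$ if $i\le a_u$ or $s_i\in R_u$. It is $u\to s_i$ if $s_i\in Q_u$ or $i>b_u$. The arcs between items are arbitrary.

\begin{definition}\label{def:anchored}
Such a tournament is \emph{anchored} if
\begin{enumerate}
\item[(A)] any two slots, of the same item or of different items, differ by at least $8$; and
\item[(B)] for all $i<j$, the sum of $8/q_u$ over the items $u$ with $s_i\in Q_u$ and $s_j\in R_u$ is at most $1$.
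\end{enumerate}
An ordering is \emph{canonical} if the spine appears in the order $s_1,\dots,s_m$ and every item $u$ is preceded by exactly $a_u$ or exactly $b_u$ spine vertices.
\end{definition}

By (A), a canonical ordering is determined by the choice of one slot for each item. Let $f_u(g)$ be the number of backward arcs between $u$ and the spine when $u$ takes slot $g$. Then
\begin{equation}\label{eq:slots}
f_u(a_u)=|R_u|,\qquad f_u(b_u)=|Q_u|.
\end{equation}

\begin{lemma}\label{lem:anchor}
Every anchored tournament has a canonical ordering of minimum cost.
\end{lemma}

\begin{proof}
Let $\sigma$ be any ordering. We construct a canonical ordering whose cost is no larger. For an item $u$, let $\cost(u)$ be the number of backward arcs of $\sigma$ between $u$ and the spine. Let $I_u$ be the number of backward arcs of $\sigma$ between $Q_u$ and $R_u$. For a slot $g$, let $d(u,g)$ be the size of the symmetric difference between $\{s_1,\dots,s_g\}$ and the set of spine vertices that precede $u$ in $\sigma$.

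\begin{claim}\label{cl:round}
Every item $u$ has a slot $g_u\in\{a_u,b_u\}$ such that
\[
\cost(u)+\frac{8I_u}{q_u}\ \ge\ f_u(g_u)+\frac{d(u,g_u)}2 .
\]
\end{claim}

\begin{proof}
Let $r$ count the vertices $s_i$ with $i\le a_u$ that follow $u$, together with those with $i>b_u$ that precede $u$. Suppose that $\lambda$ vertices of $Q_u$ precede $u$ and $\lambda'$ follow it, and that $\mu$ vertices of $R_u$ follow $u$ and $\mu'$ precede it. Then $\cost(u)=r+\lambda+\mu$ and $I_u\ge\lambda'\mu'$. By~\eqref{eq:slots},
\begin{align*}
\cost(u)-f_u(a_u)&=r+\lambda-\mu', & d(u,a_u)&=r+\lambda+\mu',\\
\cost(u)-f_u(b_u)&=r+\mu-\lambda', & d(u,b_u)&=r+\mu+\lambda'.
\end{align*}
If $\lambda'\ge q_u/4$, then $8I_u/q_u\ge2\mu'$, and we can take $g_u=a_u$. If $\mu'\ge q_u/4$, then $8I_u/q_u\ge2\lambda'$, and we can take $g_u=b_u$. Otherwise $\lambda=|Q_u|-\lambda'>3q_u/4>3\mu'$. Hence $\lambda-\mu'\ge(\lambda+\mu')/2$, and we can take $g_u=a_u$.
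\end{proof}

Let $\sigma^*$ be the canonical ordering that puts every item $u$ in slot $g_u$, and write $d_u=d(u,g_u)$. We now bound the number of inversions by the total displacement, in the spirit of Diaconis and Graham~\cite{DG}.

\begin{claim}\label{cl:inv}
At most $\frac12\sum_u d_u$ pairs of items are ordered differently by $\sigma$ and $\sigma^*$.
\end{claim}

\begin{proof}
Suppose that $u$ precedes $v$ in $\sigma$ but $g_u>g_v$. Consider a vertex $s_i$ with $g_v<i\le g_u$. If it follows $u$ in $\sigma$, then it is counted by $d_u$. Otherwise it precedes $v$, and it is counted by $d_v$. Hence $d_u+d_v\ge g_u-g_v$.

Charge the pair to whichever of its items has the larger value of $d$, breaking ties arbitrarily. An item $u$ is charged only for items $v$ with $|g_u-g_v|\le2d_u$. By (A), there are at most $2\cdot 2d_u/8=d_u/2$ such items $v\neq u$.
\end{proof}

By (B), the number of backward arcs of $\sigma$ inside the spine is at least $\sum_u 8I_u/q_u$. Let $P(\sigma)$ denote the number of backward arcs between items. The two claims show that the cost of $\sigma$ is at least
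\[
\sum_u\Bigl(\cost(u)+\frac{8I_u}{q_u}\Bigr)+P(\sigma)
\ \ge\ \sum_u\Bigl(f_u(g_u)+\frac{d_u}2\Bigr)+P(\sigma^*)-\sum_u\frac{d_u}2 .
\]
The right-hand side is the cost of $\sigma^*$.
\end{proof}

\subsection{A quadratic function for independent sets}\label{sec:quadratic}

Let $\Gamma$ be a graph on $\{1,\dots,n\}$. For each vertex $i$ we take variables $x_i,y_i,z_i\in\{0,1\}$. Put $S=\sum_i(x_i+y_i)$ and
\[
\Phi=\frac{(S-n)(S-n+1)}2+\sum_{i=1}^n z_i(y_i-x_i)+2\sum_{ij\in E(\Gamma),\ i<j}x_i(1-y_j).
\]

\begin{lemma}\label{lem:phi}
The minimum of $\Phi$ is $-\alpha(\Gamma)$.
\end{lemma}

\begin{proof}
Fix an assignment. Let $J=\{i: x_i=1,\ y_i=0\}$, and let $e(J)$ be the number of edges of $\Gamma[J]$. The first term of $\Phi$ is nonnegative because $S$ is an integer. The second term is at least $-|J|$. The third has nonnegative summands and is at least $2e(J)$. Removing one endpoint of every edge of $\Gamma[J]$ leaves an independent set, so
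\[
\Phi\ge-|J|+2e(J)\ge-\alpha(\Gamma).
\]

Conversely, let $x=z$ be the indicator vector of a maximum independent set, and let $y_i=1-x_i$. Then $S=n$, and the three terms equal $0$, $-\alpha(\Gamma)$ and $0$.
\end{proof}

Rename the variables $x_1,y_1,\dots,x_n,y_n$, in this order, as $w_1,\dots,w_{2n}$. Since $w_j^2=w_j$, the first term of $\Phi$ equals
\[
\sum_{j<j'}w_jw_{j'}-(n-1)S+\frac{n(n-1)}2 .
\]
Hence, as a multilinear polynomial, $\Phi$ has the following coefficients.
\begin{itemize}
\item Every product $w_jw_{j'}$ with $j\ne j'$ has coefficient $+1$, except that $x_iy_j$ has coefficient $-1$ when $ij\in E(\Gamma)$ and $i<j$.
\item The product $z_ix_i$ has coefficient $-1$, and $z_iy_i$ has coefficient $+1$. No other product occurs.
\item The coefficient $h_u$ of a single variable $u$ is an integer. It is $0$ if $u=z_i$, and $|h_u|\le n$ otherwise.
\end{itemize}

\subsection{The construction}\label{sec:construction}

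\begin{proof}[Proof of Theorem~\ref{thm:fast}]
The spine has $m=140n+1$ vertices. There is one item for each of the $3n$ variables, so $T$ has at most $144n$ vertices. We call $w_1,\dots,w_{2n}$ the \emph{long} items and $z_1,\dots,z_n$ the \emph{short} items. In a canonical ordering, we give a variable the value $0$ if its item is in the early slot, and the value $1$ otherwise.

\medskip\noindent\emph{Slots.}
For $1\le i\le n$ and $1\le j\le 2n$, put
\begin{gather*}
a_{z_i}=50i-50,\qquad a_{x_i}=50i-40,\qquad a_{y_i}=50i-30,\\
b_{z_i}\in\{50i-10,\ 50i-9\},\qquad b_{w_j}\in\{120n+10j,\ 120n+10j+1\}.
\end{gather*}
The choice of each late slot will be made below, to fix a parity. It does not affect the order of the slots, and condition (A) holds in every case.

\medskip\noindent\emph{Arcs between items.}
Say that items $u$ and $v$ \emph{cross} if $a_u<a_v<b_u<b_v$, or the same holds with $u$ and $v$ exchanged. Any two long items cross, and $z_i$ crosses $x_i$ and $y_i$. No other items cross. So the crossing pairs are exactly the pairs whose product occurs in $\Phi$.

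If $a_u<a_v<b_u<b_v$, then $v$ precedes $u$ exactly when $u=1$ and $v=0$. Thus an arc $u\to v$ contributes $u(1-v)$ to the cost, whereas an arc $v\to u$ contributes $1-u(1-v)$. We choose $u\to v$ if the coefficient of $uv$ in $\Phi$ is $-1$, and $v\to u$ if it is $+1$.

Arcs between items that do not cross are oriented arbitrarily. The intervals $[a_u,b_u]$ of two such items are disjoint or nested. In the first case their order is fixed. In the second case it depends only on the outer item, which is long.

It follows that in a canonical ordering, the number of backward arcs between items is a multilinear polynomial $P$ with the same quadratic terms as $\Phi$. Let $p_u$ be the coefficient of the variable $u$ in $P$. Each arc at $u$ contributes $-1$, $0$ or $1$ to $p_u$. If $u$ is short, only its two crossing pairs contribute. So $|p_u|\le 3n$ for long items and $|p_u|\le2$ for short items.

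\medskip\noindent\emph{Arcs between items and the spine.}
Let $\delta_u=h_u-p_u$. Then $|\delta_u|\le4n$ for long items and $|\delta_u|\le2$ for short items. Choose $b_u$ so that $b_u-a_u+\delta_u$ is even, and put
\[
c_u=a_u+\frac{b_u-a_u+\delta_u}2 .
\]
Then $|Q_u|-|R_u|=\delta_u$ and $q_u=(b_u-a_u-|\delta_u|)/2$. A long item has $b_u-a_u\ge70n$, so $q_u\ge33n$. A short item has $b_u-a_u\ge40$, so $q_u\ge19$. The intervals of the short items are pairwise disjoint. Therefore the sum in condition (B) is at most
\[
2n\cdot\frac8{33n}+\frac8{19}<1,
\]
and $T$ is anchored.

\medskip\noindent\emph{The cost.}
By~\eqref{eq:slots}, a canonical ordering has cost
\[
P+\sum_u\bigl(|R_u|+\delta_u\,u\bigr).
\]
This polynomial has the same linear and quadratic terms as $\Phi$. Hence it equals $\kappa+\Phi$, where the integer $\kappa$ is obtained by setting all variables to $0$. Lemmas~\ref{lem:anchor} and~\ref{lem:phi} now give $\fas(T)=\kappa-\alpha(\Gamma)$. Every step of the construction takes polynomial time.
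\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fast-lb}]
Let a formula of size $N$ be given. Proposition~\ref{prop:cubic} and Theorem~\ref{thm:fast} yield an equivalent instance of \fast{} with $O(N)$ vertices. We may assume that $k$ is at most the number of arcs, so $k=O(N^2)$. For $\varepsilon<1/2$, the two running times in the statement would decide the formula in time $2^{O(N^{1-2\varepsilon})}$ and $2^{O(N^{1-\varepsilon})}$, respectively.
\end{proof}

Because $\Gamma$ may be dense, we also obtain a consequence that does not depend on SH. Dell and van Melkebeek~\cite{DvM} proved that $n$-vertex instances of \textsc{Vertex Cover} cannot be compressed in polynomial time to $O(n^{2-\varepsilon})$ bits, for any $\varepsilon>0$, unless $\mathsf{coNP}\subseteq\mathsf{NP/poly}$. By Theorem~\ref{thm:fast}, the same holds for $n$-vertex instances of \fast.

\section{Algorithms for \textsc{Trivially Perfect}, \textsc{Threshold} and \CC}\label{sec:alg}

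We now prove Theorem~\ref{thm:alg}. We list a family that contains all the sets $D_t$ of an optimal solution, and then run a dynamic program over it. We use the following bound, a version of which appears in~\cite{FKPPV}:
\begin{equation}\label{eq:binom}
\sum_{i\le x}\binom ri\le\binom{r+x}{x}=\sum_i\binom ri\binom xi\le\sum_i\frac{(rx)^i}{(i!)^2}\le e^{2\sqrt{rx}} .
\end{equation}

\subsection{Closed pairs}

Consider a bipartite graph with sides $U,W$ and $n$ vertices. A pair $(X,Z)$ with $X\subseteq U$ and $Z\subseteq W$ is \emph{closed} if $X=U\setminus N(Z)$ and $Z=W\setminus N(X)$. Its \emph{deficit} is the number of non-edges between $U\setminus X$ and $W\setminus Z$.

\begin{lemma}\label{lem:closed}
There are $2^{O(\sqrt k)}n^{O(1)}$ closed pairs of deficit at most $k$, and they can be listed within this time.
\end{lemma}

\begin{proof}
Fix one such pair $(X_0,Z_0)$. It suffices to count the other such pairs $(X,Z)$ with $|X|=|X_0|$ and $|Z|=|Z_0|$. Let $x=|X\setminus X_0|=|X_0\setminus X|$ and $y=|Z\setminus Z_0|$. Each side of a closed pair determines the other, so $x,y\ge1$. By symmetry we may assume $x\le y$.

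Let $F$ be the graph formed by the non-edges between $U\setminus X_0$ and $W\setminus Z_0$. It has at most $k$ edges, and $X\setminus X_0$ is complete to $Z\setminus Z_0$ in $F$. By averaging, some $u\in X\setminus X_0$ and some $w\in Z\setminus Z_0$ have degree at most $k/x$ in $F$. Note that $X\setminus X_0\subseteq N_F(w)$.

Every vertex of $X_0\setminus X$ has a neighbor in $Z$, and this neighbor is not in $Z_0$. So there is a set $Y\subseteq Z\setminus Z_0\subseteq N_F(u)$ with $|Y|\le x$ and $X_0\setminus X=X_0\cap N(Y)$. Thus $X$ is determined by $x$, $u$, $w$, and two subsets of size at most $x$ of known sets of size at most $k/x$. By~\eqref{eq:binom}, there are at most $n^3e^{4\sqrt k}$ possibilities.

To list the pairs, we insert the vertices of $W$ one at a time, starting from the pair $(U,\emptyset)$. Suppose that $(X,Z)$ is closed after inserting $w$. Put $Z'=Z\setminus\{w\}$ and $X'=U\setminus N(Z')$, so that $X'\supseteq X$. Then $(X',Z')$ is closed in the graph without $w$, and its deficit is no larger. It therefore suffices to test the candidates $Z'$ and $Z'\cup\{w\}$ for each pair $(X',Z')$ on the previous list.
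\end{proof}

\subsection{Cheap sets}

\begin{definition}
A nonempty set $D\subseteq V(G)$ is \emph{cheap} if
\begin{itemize}
\item $G[D]$ is connected;
\item every vertex of $N(D)$ has a neighbor outside $N[D]$; and
\item at most $k$ non-edges have one end in $N(D)$ and the other in $N[D]$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:cheap}
All cheap sets can be listed in time $2^{O(\sqrt k)}n^{O(1)}$.
\end{lemma}

\begin{proof}
Let $D$ be cheap and let $s=|D|$. Some $a\in D$ has at most $k/s$ non-neighbors in $N(D)$. We try all choices of $s$ and $a$.

Consider the bipartite graph between $U=N(a)$ and $W=V(G)\setminus N[a]$. Put $X=D\cap U$ and $Z=W\setminus N(X)$. A vertex of $U\setminus X$ belongs to $N(D)$, so it has a neighbor outside $N[D]$, and this neighbor lies in $Z$. Hence $(X,Z)$ is closed. Its deficit is at most $k$, because $U\setminus X\subseteq N(D)$ and $W\setminus Z\subseteq N[D]$. We try all the sets $X$ given by Lemma~\ref{lem:closed}.

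It remains to recover $D$ from $X$, which we do by the branching of Fomin and Villanger~\cite{FVtw}. Start with $D_0=X\cup\{a\}$ and $S_0=U\setminus X$. While some vertex outside $D_0\cup S_0$ has a neighbor in $D_0$, take the first such vertex, and branch on adding it to $D_0$ or to $S_0$. Since $G[D]$ is connected, the branch that agrees with $D$ ends with $D_0=D$. This branch makes at most $s$ additions to $D_0$. It makes at most $\lfloor k/s\rfloor$ additions to $S_0$, because each of them is a non-neighbor of $a$ in $N(D)$. We abandon any branch that exceeds these limits. By~\eqref{eq:binom}, the search tree has $e^{2\sqrt k}n^{O(1)}$ nodes. Finally, we discard the outputs that are not cheap.
\end{proof}

\subsection{Dynamic programming}

\begin{lemma}\label{lem:opt}
Let $G$ be connected, and let $H$ be a minimum trivially perfect completion of $G$, with at most $k$ added edges. For every node $t$ of the universal clique decomposition of $H$, the set $D_t$ is cheap in $G$. Moreover, $B_t=N_G(D_{t'})\cap D_t$ for every child $t'$ of $t$.
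\end{lemma}

\begin{proof}
By the recursive characterization, $H$ stays trivially perfect if we replace $H[D_t]$ by any trivially perfect graph on $D_t$. If $G[D_t]$ were disconnected, we could thus delete the edges of $H$ between its components, contradicting minimality.

Similarly, suppose that $u\in B_t$ has no $G$-neighbor in $D_{t'}$, and delete the edges between $u$ and $D_{t'}$. The resulting graph on $D_t$ consists of the universal vertices $B_t\setminus\{u\}$ and a disjoint union of two induced subgraphs of $H$. It is trivially perfect, which again contradicts minimality. This proves the second statement.

The set $N_G(D_t)$ lies in the bags of the proper ancestors of $t$. In $H$ these bags form a clique that is complete to $D_t$, which gives the bound on non-edges. Finally, let $u\in N_G(D_t)$ lie in the bag of an ancestor $r$. The node $r$ has a child $r'$ whose subtree does not contain $t$. By the second statement, $u$ has a $G$-neighbor in $D_{r'}$, and $D_{r'}$ is disjoint from $N_G[D_t]$.
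\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Consider \TPC{} first. Components can be completed separately, so assume that $G$ is connected. Then $V(G)$ is cheap. We process the cheap sets $D$ in order of increasing size, and define $\val(D)$ as the minimum of the following numbers.
\begin{itemize}
\item The number of non-edges of $G[D]$.
\item For every cheap $D'\subsetneq D$, put $B=N(D')\cap D$. If all the components $C$ of $G[D\setminus B]$ are cheap, take the number of non-edges of $G[D]$ with an end in $B$, plus $\sum_C\val(C)$.
\end{itemize}
Each of these numbers is the size of a trivially perfect completion of $G[D]$. If the optimum is at most $k$ and $H$ is as in Lemma~\ref{lem:opt}, then induction shows that $\val(D_t)$ is at most the number of edges added inside $D_t$. So $\val(V(G))$ equals the optimum whenever the optimum is at most $k$, and exceeds $k$ otherwise. The running time follows from Lemma~\ref{lem:cheap}, and a solution is recovered by backtracking.

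\CC{} reduces to \TPC{} by Proposition~\ref{prop:transfer}.

Finally, consider \THC. Take a solution with clique $K$ and independent set $I$. We may assume that $I$ is a maximal independent set of $G$: a vertex of $K$ with no $G$-neighbor in $I$ can lose its edges to $I$ and be moved to $I$. Once $I$ is known, we complete $K$ to a clique and solve \CC{} with the remaining budget.

To find $I$, we insert the vertices of $G$ one at a time. Suppose that we have a solution for $G-v$ with clique $K'$ and independent set $I'$; if there is none, we reject. The set $I\cap K'$ is a clique in the complement of $G[K']$. This complement has at most $k$ edges, so it is $\sqrt{2k}$-degenerate, and its cliques can be listed in time $2^{\sqrt{2k}}n^{O(1)}$. This gives $2^{O(\sqrt k)}n^{O(1)}$ candidates for $J=I\cap(K'\cup\{v\})$. By maximality, $I=J\cup(I'\setminus N(J))$.
\end{proof}

\section{Hardness results for completion problems}\label{sec:hardness}

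In this section we prove Theorem~\ref{thm:completion-lb}. By Proposition~\ref{prop:transfer}, it suffices to treat \CC.

Following Yannakakis~\cite{Yannakakis}, we view it as an ordering problem. Identify each vertex of $B$ with its neighborhood, which we assume to be a nonempty subset of $A$. Given an ordering of $A$, a set \emph{ends} at the position of its last element. The \emph{cost} of the ordering is the sum of the positions at which the sets end. A bipartite graph is a chain graph exactly when all the sets are prefixes of one ordering. So the optimum of \CC{} is the minimum cost minus the number of edges.

Let $\Gamma$ be a cubic graph with $n$ vertices and edges $e_1,\dots,e_m$, and let $0\le c\le n$. As in Section~\ref{sec:fast}, we compute the interaction between distant parts of the construction exactly.

\paragraph{Elements.}
Let $M=\{(j,u): u\in e_j\}$, and let $M_j$ consist of the elements of $M$ whose first coordinate is at most $j$. Put $A=V(\Gamma)\cup M$.

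\paragraph{Sets.}
The side $B$ consists of
\begin{itemize}
\item three copies of $\{u\}$, for every $u\in V(\Gamma)$;
\item the \emph{edge set} $\{u,(j,u)\}\cup M_{j-1}$ and the \emph{mirror set} $\{u\}\cup M_{m+1-j}$, for every $(j,u)\in M$; and
\item $\ell=12m-6c-3$ copies of $M$.
\end{itemize}
Since $m=3n/2$, we have $\ell>0$ and $|A|+|B|=O(n)$.

\begin{lemma}\label{lem:shape}
Some ordering of minimum cost lists a subset of $V(\Gamma)$, then $M$ sorted by the first coordinate, and then the rest of $V(\Gamma)$.
\end{lemma}

\begin{proof}
If $j<j'$, then every set that contains an element $(j',\cdot)$ also contains both elements $(j,\cdot)$. Hence swapping two elements of $M$ that appear in the wrong order does not increase the cost, and we may assume that $M$ is sorted.

Suppose that some vertex of $\Gamma$ lies between two elements of $M$, and let $u$ be the first such vertex. Move $u$ to just before the $t$ elements of $M$ that precede it. The copies of $\{u\}$ gain $3t$ in total, and no set containing $u$ ends later than before. A set not containing $u$ is delayed only if it ends at one of these $t$ elements, and then by exactly $1$. None of these elements is the last element of $M$. So each of them ends at most one edge set and two mirror sets. The cost does not increase, and we repeat.
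\end{proof}

\begin{lemma}\label{lem:chain}
The minimum cost equals $\kappa+\min_{C\subseteq V(\Gamma)}\bigl(3(|C|-c)^2+e(V(\Gamma)\setminus C)\bigr)$. Here $e(\cdot)$ counts the edges spanned by a set, and $\kappa$ is a polynomial-time computable integer that depends only on $n$ and $c$.
\end{lemma}

\begin{proof}
Consider the orderings of Lemma~\ref{lem:shape} that begin with a given set $C$, and let $p=|C|$. The contributions to the cost are as follows.
\begin{itemize}
\item The singletons contribute $3\bigl(\binom{n+1}2+2m(n-p)\bigr)$.
\item For $(j,u)\in M$ with $u\in C$, the mirror set ends at $p+2(m+1-j)$. The edge set ends at $p+2j-1$ or $p+2j$, depending on whether $(j,u)$ is the first or the second element with first coordinate $j$. With the best choices, these sets contribute $3p(2p+2m+2)$ minus the number of edges covered by $C$.
\item For $u\notin C$, the three edge sets and the three mirror sets of $u$ end at $u$. They contribute
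\[
6\sum_{i=p+1}^n(i+2m)=3n(n+1)-3p(p+1)+12m(n-p).
\]
\item The copies of $M$ contribute $\ell(p+2m)$.
\end{itemize}
Up to terms that do not depend on $C$, the sum is $3p^2+(\ell+3-12m)p+e(V(\Gamma)\setminus C)$. Since $\ell+3-12m=-6c$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:completion-lb}]
By Lemma~\ref{lem:chain}, the minimum cost is at most $\kappa$ if and only if $\Gamma$ has a vertex cover of size $c$. Together with Propositions~\ref{prop:cubic} and~\ref{prop:transfer}, this gives instances with $O(N)$ vertices, and hence with $k=O(N^2)$. The lower bound follows as in the proof of Theorem~\ref{thm:fast-lb}.
\end{proof}

\section{Conclusion}

We gave a reduction from \textsc{Independent Set} to \fast{} that increases the number of vertices only by a constant factor. Under SH, it shows that the exponent $1/2$ in the known algorithms for \fast{} is optimal. We reached the same conclusion for three completion problems, for which we also gave faster algorithms. Figure~\ref{fig:table} summarizes the results.

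\begin{figure}[ht]
\centering
\begin{tabular}{lllll}
 & \multicolumn{2}{l}{Exponent of the algorithm} & \multicolumn{2}{l}{Excluded exponent}\\
Problem & Before & Now & Before~\cite{BCKMP} & Now\\ \hline
\fast & $\sqrt k$~\cite{Feige,KS} & $\sqrt k$ & $k^{1/4}/\log^c k$ & $k^{1/2-\varepsilon}$\\
\TPC & $\sqrt k\log k$~\cite{DFPV} & $\sqrt k$ & $k^{1/4}/\log^c k$ & $k^{1/2-\varepsilon}$\\
\THC & $\sqrt k\log k$~\cite{DFPV} & $\sqrt k$ & $k^{1/4}/\log^c k$ & $k^{1/2-\varepsilon}$\\
\CC & $\sqrt k\log k$~\cite{FV} & $\sqrt k$ & $k^{1/4}/\log^c k$ & $k^{1/2-\varepsilon}$
\end{tabular}
\caption{An entry $g(k)$ stands for time $2^{O(g(k))}n^{O(1)}$. The earlier lower bounds assume ETH, and the new ones assume SH.}
\label{fig:table}
\end{figure}

Our reductions are linear, so under ETH they would have excluded time $2^{o(\sqrt k)}n^{O(1)}$. Under SH they determine the power of $k$, but they do not exclude a subpolynomial saving in the exponent. We leave the following questions open.
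\begin{itemize}
\item Can a subexponential algorithm for \SAT{} be used to solve \fast{} in time $2^{o(\sqrt k)}n^{O(1)}$? Theorem~\ref{thm:fast} shows that such a running time would in turn give a subexponential algorithm for \SAT.
\item Does Lemma~\ref{lem:anchor} have an analogue for constraints on triples? It could give tight bounds for betweenness in complete instances, which was studied in~\cite{KS}.
\end{itemize}

\end{document}
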